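# Whitham Averaging without Resonances: Application to Isomonodromy Equations of Arbitrary Rank and to Discrete Painlevé Equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** When its parameters are large, an equation of Painlevé type is formally a slow deformation of an algebraically integrable system. Its solutions are expected to be modulated abelian functions, with a spectral curve whose periods have constant real parts. We prove this for the Jimbo–Miwa–Ueno equations of every rank and for discrete Painlevé equations, including the elliptic one, for as long as the curve stays smooth. The results hold for all initial phases, are uniform through the poles, and determine the phases as well as the curve. They come with a general averaging theorem that has an exponentially small error and needs no nonresonance condition. Its proof averages the Cauchy–Riemann equations of the phase space, which have no small divisors, in place of the equations of motion. For the Schlesinger systems and the discrete equations we also show that almost every curve remains smooth, so that the asymptotic description is global.

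## 1 Introduction

### 1.1 Equations of Painlevé type with a small parameter

The Schlesinger system for $N\times N$ matrices $A_1,\dots,A_m$ with sum zero is
$$
\varepsilon\frac{\partial A_j}{\partial z_i}=\frac{[A_i,A_j]}{z_i-z_j},\qquad i\ne j. \tag{1.1}
$$
The case $N=2$, $m=4$ is the Painlevé-VI equation, and $\varepsilon\to0$ is its large-parameter limit. With $A(z)=\sum_i A_i/(z-z_i)$, the system (1.1) is the Fuchsian case of the Jimbo–Miwa–Ueno equations [JMU]
$$
\varepsilon\,\partial_tA=[B,A]+\varepsilon\,\partial_zB, \tag{1.2}
$$
which preserve the monodromy data of $\varepsilon\Psi_z=A\Psi$.

For difference equations the small parameter is the step size. An example is the $q$-Painlevé-VI equation [JS]
$$
g\bar g=b_3b_4\frac{(f-a_1e^t)(f-a_2e^t)}{(f-a_3)(f-a_4)},\qquad
f\bar f=a_3a_4\frac{(\bar g-b_1e^t)(\bar g-b_2e^t)}{(\bar g-b_3)(\bar g-b_4)}. \tag{1.3}
$$
Here the bar denotes $t\mapsto t+\varepsilon$, and $q=e^\varepsilon=a_3a_4b_1b_2/(a_1a_2b_3b_4)$. It is a degeneration of the elliptic Painlevé equation, which heads Sakai's classification [Sa].

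### 1.2 Formal degeneration to integrable systems

Buckingham and Miller [BM] study the algebraic solutions of the Painlevé-III ($\mathrm D_7$) equation. After scaling, with $\varepsilon=1/n$, that equation reads
$$
\varepsilon^2\Big(U''-\frac{U'^2}{U}+\frac{U'}{y}\Big)=\frac{8U^2+2}{y}-\frac1U. \tag{1.4}
$$
On the scale $\varepsilon$ it formally becomes a Weierstraß equation. They point out that this calculation fixes neither the energy nor the phase of the elliptic function, and that it is not a proof. They then identify the energy from a Riemann–Hilbert problem: it is selected by the *Boutroux conditions*, which make the periods of a spectral curve purely imaginary.

The same three issues arise for (1.1)–(1.3). Freezing the time in (1.2) gives an isospectral flow, which is linear on the Jacobian of the curve $\det(\lambda-A(z))=0$ [Ga, Be]. Freezing it in (1.3) gives a Quispel–Roberts–Thompson (QRT) map, which is a translation on each curve of an elliptic pencil [Ts].

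Flaschka and Newell [FN] proposed that isomonodromic solutions are Whitham modulations of isospectral ones. The modulation equations were derived formally by Vereschagin [Ve], Takasaki [Ta] and Krichever [Kr], among others. In the form appropriate to complex solutions, they are
$$
\operatorname{Re}\oint_\gamma\lambda\,dz=\text{constant}\qquad\text{for every cycle }\gamma. \tag{1.5}
$$

### 1.3 Earlier rigorous work

Elliptic asymptotics of the classical Painlevé equations go back to Boutroux [Bo]. They have been justified by WKB and steepest-descent analysis of $2\times2$ linear problems; see [Ki, FIKN, BoM, BM2, Sh]. Direct approaches to Painlevé-I use Okamoto's space of initial conditions [DJ] or asymptotically conserved quantities [CCH]. Formal expansions to all orders and their resurgence are studied in [Iw, IT]. A local analysis of a discrete equation is given in [Jo].

We know of no general justification of (1.5) for $N\ge3$, or of its analogue for $q$-difference and elliptic Painlevé equations. There are two difficulties.

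- The isomonodromy method needs a global Stokes graph, which is hard to control in higher rank.
- Classical averaging meets resonances as soon as there are two real frequencies. In general it then fails for some initial data, and it gives no control of the phases [AKN, Chapter 6].

### 1.4 Main aims of the paper

Our aim is to show that neither difficulty affects equations of Painlevé type.

- Theorem 4.1 is an averaging theorem for holomorphic flows and maps near a family of abelian varieties. It describes every solution, including its phases, with error $O(e^{-c/\varepsilon})$ over $O(1/\varepsilon)$ oscillations. It needs neither a Lax pair nor a Hamiltonian structure.
- Theorem 5.2 applies this to (1.2) in every rank. It proves (1.5) and gives an explicit formula for the phases.
- Theorem 5.3 shows that for (1.1) the description is global for almost every initial curve.
- Theorem 6.1 gives the corresponding local and global results for discrete Painlevé equations.

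We do not treat passage through singular curves. We also take the constants of a solution from its initial values, not from its monodromy data.

The iteration in Section 3.1 combines Neishtadt's one-phase averaging [Ne] with Moser's use of commutativity [Mo]. The WKB periods of Section 5.1 are those of Voros [Vo], and their use as coordinates is familiar from [GMN]. The new idea is to apply averaging to the complex structure of the phase space, after which every holomorphic evolution is found to be averaged already. Appendix A illustrates the method on (1.4).

## 2 Phase coordinates near a family of abelian varieties

Let $M$ be a complex manifold and $\varepsilon\colon M\to\mathbb C$ a holomorphic submersion with level sets $M_\varepsilon$. Suppose that $\pi\colon M_0\to\mathcal B$ is a proper holomorphic submersion whose fibers form a polarized family of $g$-dimensional abelian varieties, with no origin marked. We call this a *slow family*.

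A holomorphic vector field $V$ on $M$ is *admissible* if $V\varepsilon=0$ and $V$ is tangent to the fibers of $\pi$. A holomorphic map $G$ from a neighborhood of $M_0$ to $M$ is *admissible* if $\varepsilon\circ G=\varepsilon$ and $G$ translates each fiber of $\pi$ within itself. We study the evolutions
$$
\varepsilon\frac{dp}{ds}=\sum_i a_i(s)V_i(p)\qquad\text{or}\qquad p_{n+1}=G(p_n),\quad s=n\varepsilon, \tag{2.1}
$$
where the sum is finite and the $a_i$ are smooth complex functions. In applications, holomorphy along the *compact* fibers expresses the Painlevé property or singularity confinement.

We may also be given holomorphic times $t\colon M\to\mathbb C^l$ such that $(t,\varepsilon)$ is a submersion. They are constant on the fibers of $\pi$, and we include them among the local coordinates $b$ on $\mathcal B$.

All asymptotic statements concern $\varepsilon\downarrow0$. The notation $u\simeq v$ means $u-v=O(e^{-c/\varepsilon})$ for some $c>0$, uniformly on a domain that may be shrunk independently of $\varepsilon$. Such relations between holomorphic functions can be differentiated.

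Center $b$ at a point of $\mathcal B$. Choose a local section of $\pi$ and a symplectic homology basis, and normalize the period matrix to $(I,\tau(b))$. Then $\operatorname{Im}\tau$ is invertible. Put $\mathbb T=\mathbb R^{2g}/\mathbb Z^{2g}$ and $\theta=(\theta',\theta'')$, and set
$$
U_0(\theta,b)=[\theta'+\tau(b)\theta'']\in\pi^{-1}(b).
$$
For real $\theta$ this is a diffeomorphism onto a neighborhood of the fiber. It is holomorphic on
$$
\mathcal D_r=\{(\theta,b):\ \theta\in\mathbb C^{2g}/\mathbb Z^{2g},\ |\operatorname{Im}\theta_j|<r,\ |b_j|<r\}.
$$

**Lemma 2.1.** *For small $r$, the map $U_0$ extends to a holomorphic map $U\colon\mathcal D_r\times\{|\varepsilon|<r\}\to M$ that preserves $\varepsilon$ and $t$.*

*Proof.* By Grauert's embedding theorem [Gr], $M$ has a real-analytic Riemannian metric. Orthogonal lifting gives a real-analytic vector field $\Xi$ with $\Xi\varepsilon=1$ and $\Xi t=0$. For real $\theta$, $b$, $\varepsilon$, put $U=\exp(\varepsilon\Xi)\,U_0(\theta,b)$. This real-analytic map extends holomorphically to a complex neighborhood of the compact set $\mathbb T\times\{0\}\times\{0\}$. The required identities persist by analytic continuation. ∎

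For fixed $\theta''$ and small $\varepsilon$, the map $(\theta',b)\mapsto U$ is a local biholomorphism into $M_\varepsilon$. The kernel of its full differential in $(\theta,b)$ is therefore spanned by unique fields
$$
L_a=L_a^0+P_a,\qquad L_a^0=\partial_{\theta''_a}-\sum_c\tau_{ca}(b)\,\partial_{\theta'_c},\qquad a=1,\dots,g, \tag{2.2}
$$
where $P_a=O(\varepsilon)$ has no $\theta''$- or $t$-component. We call them the *Cauchy–Riemann fields*. They commute, since their brackets lie in the kernel and have no $\theta''$-component.

We use the norm
$$
\|u\|_r=\sum_{k\in\mathbb Z^{2g}}e^{2\pi r|k|_1}\sup_{|b_j|<r}|u_k(b)|,
$$
where $u_k$ are the Fourier coefficients in $\theta$. It is submultiplicative and dominates the supremum on $\mathcal D_r$. It is controlled by the supremum on any fixed larger domain. Cauchy's inequality gives $\|\partial u\|_{r-\delta}\le\|u\|_r/\delta$.

The next lemma expresses the absence of small divisors.

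**Lemma 2.2.** *Let $D_a$ denote either $L_a^0$ acting on functions, or $[L_a^0,\cdot\,]$ acting on fields without $\theta''$- or $t$-components. On elements of mean zero there are operators $R_a$, commuting with every $D_c$, such that*
$$
\sum_aR_aD_a=1.
$$
*They are bounded in $\|\cdot\|_\rho$, uniformly for $\rho\le r$, provided $r$ is small.*

*Proof.* On the $k$-th Fourier coefficient, $D_a$ is multiplication by $2\pi i\,d_a(k,b)+n_a(b)$, where
$$
d(k,b)=k''-\tau(b)^{\mathsf T}k'.
$$
For functions $n_a=0$. For fields, $n_a$ sends $b$-components to $\theta'$-components and annihilates the latter, so $n_an_c=0$.

Since $\operatorname{Im}\tau$ is invertible, $|d(k,0)|\ge c|k|$. Put
$$
c_a(k)=\frac{\overline{d_a(k,0)}}{2\pi i\,|d(k,0)|^2}.
$$
Then $\sum_a c_aD_a$ is the sum of a scalar $1+O(|b|)$ and a bounded matrix of square zero, uniformly in $k\neq0$. On the $k$-th coefficient take $R_a=c_a\big(\sum_e c_eD_e\big)^{-1}$. ∎

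## 3 Removal of the oscillations

### 3.1 First step: averaging the Cauchy–Riemann fields

Write $P=\bar P+\tilde P$ for the decomposition into the mean over $\theta$ and the remainder.

**Lemma 3.1.** *There are holomorphic changes of variables $\Phi_\varepsilon=\mathrm{id}+O(\varepsilon)$ on $\mathcal D_{r/4}$, preserving $\theta''$ and $t$, after which $P_a=O(\varepsilon)$ and $\tilde P_a\simeq0$. The maps $\Phi_\varepsilon$ have a complete asymptotic expansion in powers of $\varepsilon$.*

*Proof.* After decreasing $r$, we have $\|P_a\|_r\le C_0\varepsilon$. We describe one step of an iteration. Assume that $\|P_a\|_\rho\le2C_0\varepsilon$ and put $\kappa=\max_a\|\tilde P_a\|_\rho$. Let $\delta\ge C_1\varepsilon$, where $C_1$ is a large constant.

The oscillating part of $[L_a,L_c]=0$ is
$$
D_a\tilde P_c-D_c\tilde P_a=e_{ac},
$$
where $-e_{ac}$ is the oscillating part of $[P_a,P_c]$. The bracket $[\bar P_a,\bar P_c]$ does not contribute to it, so $\|e_{ac}\|_{\rho-\delta}\le C\varepsilon\kappa/\delta$. The field $\xi=\sum_cR_c\tilde P_c$ therefore satisfies
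$$
\|\xi\|_\rho\le C\kappa,\qquad D_a\xi=\tilde P_a+\sum_cR_ce_{ac}.
$$

Pulling back by the time-one flow of $\xi$ replaces $P_a$ with
$$
P_a^+=P_a-D_a\xi+\sum_{j\ge1}\operatorname{ad}_\xi^j\Big(\frac{P_a}{j!}-\frac{D_a\xi}{(j+1)!}\Big).
$$
Cauchy's inequality, applied $j$ times with loss $\delta/j$, gives
$$
\|\operatorname{ad}_\xi^j\eta\|_{\rho-2\delta}\le(Cj\kappa/\delta)^j\|\eta\|_{\rho-\delta}.
$$
For large $C_1$ the flow is thus defined, the series converges, and
$$
\|P_a^+-\bar P_a\|_{\rho-2\delta}\le C\frac{\varepsilon}{\delta}\,\kappa. \tag{3.1}
$$
The constant $C$ does not depend on $C_1$.

Take $\delta=C_1\varepsilon$ with $C_1\ge2C$. Each step halves $\kappa$, so the bound $2C_0\varepsilon$ persists and the sum of the norms of the generators is $O(\varepsilon)$. After $\lfloor r/(4C_1\varepsilon)\rfloor$ steps, $\kappa$ is exponentially small and the radius has decreased by at most $r/2$.

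The formulas for a step do not involve $\delta$, and any fixed number $j$ of steps depends holomorphically on $\varepsilon$. Estimating these $j$ steps by (3.1) with $\delta=r/(8j)$ gives $\kappa=O(\varepsilon^{j+1})$ at radius $3r/4$. Estimating the remaining steps as before shows that they change the transformation by $O(\varepsilon^{j+1})$ on $\mathcal D_{r/4}$. This proves the existence of the expansion. ∎

We call $U_\varepsilon=U(\cdot,\varepsilon)\circ\Phi_\varepsilon$ a *normalized chart*. From now on, $L_a$ denotes its Cauchy–Riemann fields. Thus $[\partial_{\theta_j},L_a]\simeq0$.

### 3.2 Second step: rigidity of holomorphic objects

**Lemma 3.2.** *Let $u$ be a uniformly bounded holomorphic vector function of mean zero on a fixed complex neighborhood of $\mathbb T\times\{b\}$. If $L_au\simeq Q_au$ for all $a$, with holomorphic matrices $Q_a=O(\varepsilon)$, then $u\simeq0$.*

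*Proof.* Lemma 2.2 gives $u\simeq\sum_aR_a(Q_a-P_a)u$. Hence, for norms centered at $b$,
$$
\|u\|_{\rho-\delta}\le C(\varepsilon/\delta)\|u\|_\rho+Ce^{-c/\varepsilon}.
$$
Take $\delta=2C\varepsilon$ and iterate a number of times proportional to $1/\varepsilon$. ∎

An admissible field $V$ has a unique lift $\widehat V$ by $U_\varepsilon$ with no $\theta''$-component. It commutes with the $L_a$, for the same reason that they commute with one another.

An admissible map also lifts. We allow the source and target to carry different normalized charts $U_\varepsilon$ and $U_\varepsilon^\sharp$ with the same homology basis, so that a change of chart is included by taking $G=\mathrm{id}$.

At $\varepsilon=0$ the map is a translation by a vector $v(b)$. At the base point under consideration, write $v=v'+\tau v''$ with $v',v''$ real. Near that point, a lift for $\varepsilon=0$ is given by
$$
\theta\mapsto\big(\theta'+v(b)-\tau(b)v'',\ \theta''+v''\big),
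$$
and it stays close to the real torus. The implicit function theorem continues it uniquely to
$$
\widehat G(\theta,b)=\big(\theta'+f(\theta,b),\ \theta''+v'',\ \beta(\theta,b)\big),\qquad G\circ U_\varepsilon=U_\varepsilon^\sharp\circ\widehat G.
$$
This lift carries $L_a$ to $L_a^\sharp$.

**Lemma 3.3.** *We have $\partial_\theta f\simeq0$, $\partial_\theta\beta\simeq0$ and $\partial_\theta\widehat V\simeq0$.*

*Proof.* The $b$-component of $\widehat G_*L_a=L_a^\sharp$ gives $L_a\beta\simeq\bar P_a^{\sharp,b}(\beta)$. Differentiation in $\theta_j$ gives
$$
L_a(\partial_{\theta_j}\beta)\simeq d\bar P_a^{\sharp,b}(\beta)\,\partial_{\theta_j}\beta.
$$
The coefficient is $O(\varepsilon)$, so $\partial_{\theta_j}\beta\simeq0$ by Lemma 3.2.

The $\theta'$-component says that $L_a(\theta'+f)$ is a function of $\beta$, up to an exponentially small error. Hence $L_a(\partial_{\theta_j}f)\simeq0$, and Lemma 3.2 applies again.

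For the vector field, $[L_a,\widehat V]=0$ gives
$$
L_a\widehat V^b\simeq d\bar P_a^b\cdot\widehat V^b,\qquad
L_a\widehat V^{\theta'}\simeq d(\bar P_a^{\theta'}-\tau_{\cdot a})\cdot\widehat V^b.
$$
The same two steps apply to these equations. ∎

## 4 The averaging theorem

**Theorem 4.1.** *Consider either evolution (2.1) on a slow family.*

*(a) Near each fiber of $\pi$, a normalized chart gives coordinates $\theta\in\mathbb T$ and $b$ on $M_\varepsilon$ in which the evolution takes the respective form*
$$
\begin{aligned}
&\frac{db}{ds}\simeq F(b,s;\varepsilon), &&\varepsilon\frac{d\theta}{ds}\simeq\nu(b,s;\varepsilon),\\
&b_{n+1}\simeq b_n+\varepsilon F(b_n;\varepsilon),\qquad &&\theta_{n+1}\simeq\theta_n+\nu(b_n;\varepsilon).
\end{aligned} \tag{4.1}
$$
*The smooth functions $F$ and $\nu$ do not depend on $\theta$. They and $U_\varepsilon$ have complete asymptotic expansions in $\varepsilon$, which may be differentiated in the other variables. The leading term of $F$ is a vector field on $\mathcal B$ independent of the chart, called the Whitham field.*

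*(b) Let $b^0(s)$, $0\le s\le S$, be an integral curve of the Whitham field. There are a neighborhood $\mathcal N\subset M$ of $\pi^{-1}(b^0(0))$ and a finite partition of $[0,S]$, with a normalized chart for each interval, having the following property. Every solution starting in $\mathcal N$ with $\varepsilon>0$ exists for $0\le s\le S$, and on each interval*
$$
p(s)=U_\varepsilon\big(\theta(s),b(s)\big)+O(e^{-c/\varepsilon}), \tag{4.2}
$$
*where $(\theta,b)$ solves (4.1) with equalities. The estimate is uniform in the solution. Up to exponentially small errors, consecutive charts are related by maps that commute with translations of $\theta$.*

*Proof.* On $\{\theta\text{ real}\}$, the map $U_\varepsilon$ is $C^1$-close to the embedding $U_0$. It is therefore a coordinate map.

In these coordinates, the field $\sum_i a_iV_i$ is represented by
$$
\sum_ia_i\widehat V_i+\sum_a\sigma_aL_a,
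$$
where $\sigma\in\mathbb R^g$ is chosen to make the $\theta'$-component real. This is a linear system for $\sigma$ with the invertible matrix $\operatorname{Im}\tau+O(\varepsilon)$. By Lemmas 3.1 and 3.3, all coefficients may be replaced by their means, with an exponentially small error. The $b$-components are $O(\varepsilon)$. This proves (4.1) for flows.

For a map, follow $\widehat G$ by the time-one flow of $\sum_a\sigma_aL_a^\sharp$, which does not change the image point in $M$. The imaginary part of $f$ is small near the base point. The implicit function theorem thus gives a unique small real $\sigma$ that returns $\theta'$ to real values. All coefficients may again be replaced by their means. This proves (4.1) for maps, and also the assertion about changes of chart. The expansions come from Lemma 3.1.

Gronwall's inequality, or its discrete version, shows that dropping the errors in (4.1) changes $b$ by $O(e^{-c/\varepsilon})$ on bounded $s$-intervals. Integration then shows that $\theta$ changes by $O(\varepsilon^{-1}e^{-c/\varepsilon})$.

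In particular, the leading term of $F$ describes the limits of projections of solutions to $\mathcal B$, so it is independent of the chart. For (b), cover $b^0([0,S])$ by finitely many charts, transport the homology basis along the curve, and take $\mathcal N$ small. ∎

No arithmetic property of the frequency $\nu$ has been used. It may cross resonances or remain on one.

## 5 Derivation of the Whitham equations in arbitrary rank

Let $D=\sum_i(r_i+1)z_i$ have degree at least $3$, with distinct $z_i\in\mathbb C$ and $r_i\ge0$. Let $A(z)\,dz$ be an $N\times N$ rational one-form with poles bounded by $D$. Assume that its leading coefficient at each $z_i$ has distinct eigenvalues. The eigenvalues of $A$ then have expansions
$$
\lambda=\partial_zT_{i,a}+\frac{\mu_{i,a}}{z-z_i}+O(1),\qquad a=1,\dots,N,
$$
where $T_{i,a}$ is a polynomial in $(z-z_i)^{-1}$ without constant term. The *times* $t$ of (1.2) are the $z_i$ and the coefficients of the $T_{i,a}$. The *exponents* $\mu_{i,a}$ sum to zero and are conserved. The matrices $B$ are recalled in Appendix B.

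We regard the spectral curve $C$ as a compact curve in the total space of $K_{\mathbb P^1}(D)$. Let $\m{B}$ be the space of smooth such curves that are unramified over $D$, with the $z_i$ varying and the sheets over them ordered. We assume that their genus $g$ is positive. Put
$$
Z_\gamma(C)=\oint_\gamma\lambda\,dz.
$$

For fixed $z_i$, adjunction identifies first-order deformations of $C$ with the differentials $\delta\lambda\,dz$ whose poles are bounded by $D$. The deformations that fix all times and exponents correspond to holomorphic differentials. A holomorphic differential is determined by the real parts of its periods, and these can be prescribed freely.

It follows that the times, the exponents, and $\operatorname{Re}Z_{\gamma_j}$ for a homology basis $\gamma_1,\dots,\gamma_{2g}$ are local coordinates on $\mathcal B$. A *Whitham family* over a smooth path $t(s)$ is a path $C_s$ in $\mathcal B$ with times $t(s)$, constant exponents, and constant $\operatorname{Re}Z_\gamma$.

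To include the poles of solutions, we replace $A$ by an $\varepsilon$-connection on a vector bundle $E$ of rank $N$ and degree zero over $\mathbb P^1$. Such a connection is locally $\varepsilon d-A\,dz$. Under a change of frame,
$$
A\mapsto \mathsf gA\mathsf g^{-1}+\varepsilon\,\mathsf g_z\mathsf g^{-1}. \tag{5.1}
$$

**Lemma 5.1.** *An open subset of the moduli space of these connections is a slow family $M$ over $\mathcal B$, with local universal families. The fibers of $\pi$ are the Jacobians of the spectral curves. The equations (1.2) extend to admissible fields on $M$. In a local universal family, each field acts by*
$$
VA=[\widetilde B,A]+\varepsilon\,\partial_z\widetilde B, \tag{5.2}
$$
*where $\widetilde B$ is holomorphic in the point of $M$ and in $z\notin D$.*

The proof is in Appendix B. A point of $M_0$ consists of a curve $C$ and the line bundle $\mathcal L$ of eigenvectors, which has degree $1-g-N$. Choose a theta characteristic $K_C^{1/2}$, continuously along any path of curves. The bundle
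$$
\mathcal L\otimes K_C^{1/2}(z^*\infty) \tag{5.3}
$$
has degree zero. It therefore has a nowhere vanishing multivalued holomorphic section with unimodular multipliers $\chi(\gamma)$, unique up to a constant. We write points of $M_0$ as pairs $(C,\chi)$.

**Theorem 5.2.** *Let $C_s^0$, $0\le s\le1$, be a Whitham family over $t(s)$. There is a neighborhood $\mathcal N\subset M$ of $\pi^{-1}(C_0^0)$ with the following property. Let $p(s)$ be any solution of (1.2) along $t(s)$ with $p(0)\in\mathcal N$ and $\varepsilon>0$. Then $p(s)$ has the representation (4.2) on $[0,1]$. Moreover, there are a Whitham family $C_s$ and a character $\chi_0$ such that, uniformly in $s$ and in the solution,*
$$
\operatorname{dist}\big(p(s),(C_s,\chi_s)\big)=O(\varepsilon),\qquad
\chi_s(\gamma)=\chi_0(\gamma)\exp\frac{Z_\gamma(C_0)-Z_\gamma(C_s)}{\varepsilon}. \tag{5.4}
$$
*The pair $(C_0,\chi_0)$ is obtained from $p(0)$ by (5.7) and (5.8) below.*

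**Theorem 5.3.** *For the Schlesinger system, fix the exponents and vectors $v_1,\dots,v_k\in\mathbb C^m$. Consider the curves in $\mathcal B$ with these exponents for which the polygon starting at $(z_1,\dots,z_m)$, with successive sides $v_j$, has no collision of poles. Among them, the curves that continue to a Whitham family along the whole polygon form an open set of full measure.*

**Remark 5.4.** Off the theta divisor, $(C,\chi)$ represents a Lax matrix given by the classical theta-function formulas. At a fixed distance from this divisor, (5.4) says that the solution $A(z)$ is conjugate to that matrix up to $O(\varepsilon)$. Near the divisor, (5.4) describes the solution through its poles. The Boutroux conditions are the case in which all the constants in (1.5) vanish.

Sections 5.1–5.3 prove Theorem 5.2. Divide $[0,1]$ into finitely many short intervals. On each, choose loops $\gamma_j$ with fixed projections to the $z$-plane, avoiding the poles and branch points. All estimates take place in a compact neighborhood of the corresponding Jacobians. We cover it by finitely many universal families, trivialized near these loops.

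### 5.1 WKB periods

Near such a loop $\gamma$, the eigenvalue $\lambda$ of $A$ is simple. Choose holomorphic right and left eigenvectors $r_0$ and $l$ with $lr_0=1$. Inverting $A-\lambda$ on $\ker l$, we can recursively construct $r=r_0+\varepsilon r_1+\varepsilon^2r_2$ and $\Lambda$ such that
$$
Ar-\varepsilon r_z=\Lambda r+O(\varepsilon^3),\qquad
\Lambda=\lambda-\varepsilon\,l\,\partial_zr_0+\varepsilon^2\Lambda_2. \tag{5.5}
$$
Define $W_\gamma=\oint_\gamma\Lambda\,dz$.

We claim that $W_\gamma$ is independent of all choices modulo $2\pi i\varepsilon\mathbb Z+O(\varepsilon^3)$. Let $(\tilde r,\tilde\Lambda)$ be another solution of the first equation in (5.5), with $\tilde\Lambda=\lambda+O(\varepsilon)$ and with $|\tilde r|$ bounded above and below. Write $\tilde r=fr+q$, where $lq=0$. Then
$$
(A-\tilde\Lambda)q-\varepsilon q_z+\big((\Lambda-\tilde\Lambda)f-\varepsilon f_z\big)r=O(\varepsilon^3).
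$$
Projection to $\ker l$ along $r$ gives $|q|\le C\varepsilon|q_z|+O(\varepsilon^3)$. Three applications of Cauchy's inequality give $q=O(\varepsilon^3)$. Thus $f$ does not vanish and
$$
\tilde\Lambda=\Lambda-\varepsilon f_z/f+O(\varepsilon^3),
$$
which proves the claim.

Under (5.1), the pair $(\mathsf gr,\Lambda)$ solves the transformed equation. Hence $W_\gamma$ is also unchanged, to the same accuracy, by any change of frame that is bounded together with its inverse.

### 5.2 Conservation of the periods

On an $s$-interval of length $c\varepsilon$, the solution remains in one of our universal families. Integrating (5.2) shows that $A$ changes near $\gamma$ by a bounded transformation (5.1) with bounded inverse. So $W_\gamma$ changes by $O(\varepsilon^3)$ modulo $2\pi i\varepsilon\mathbb Z$.

Summing over $O(1/\varepsilon)$ such intervals gives
$$
W_\gamma(p(s))=\text{constant}+O(\varepsilon^2)\pmod{2\pi i\varepsilon\mathbb Z}, \tag{5.6}
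$$
for as long as the solution remains in the compact neighborhood.

### 5.3 Recovery of the solution and completion of the proof of Theorem 5.2

Given $p\in M_\varepsilon$, let $C=C(p)$ be the nearby curve with the same times and exponents that satisfies
$$
\operatorname{Re}Z_{\gamma_j}(C)=\operatorname{Re}W_{\gamma_j}(p),\qquad j=1,\dots,2g. \tag{5.7}
$$
The times, the exponents and $\varepsilon$ are independent functions on $M$, apart from the relation $\sum\mu_{i,a}=0$. Since $W_\gamma$ reduces to $Z_\gamma$ on $M_0$, there is a point $p_0=(C,\chi)$ within $O(\varepsilon)$ of $p$. We claim that
$$
\chi(\gamma_j)=\pm\exp\frac{W_{\gamma_j}(p)-Z_{\gamma_j}(C)}{\varepsilon}+O(\varepsilon), \tag{5.8}
$$
where the sign is the multiplier of $(dz)^{1/2}$ along $\gamma_j$.

Join $p_0$ to $p$ by a coordinate segment on which the times and exponents are constant. In local frames, $A_p=A_0+\varepsilon\dot A+O(\varepsilon^2)$, with $\dot A$ bounded away from $D$. Let $r$ now be a local generator of $\mathcal L$, and let $l$ be the left eigenvector of $A_0$ with $lr=1$. Put
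$$
\alpha=l\dot Ar\,dz-l\,dr.
$$
By (5.5),
$$
\frac{W_\gamma(p)-Z_\gamma(C)}{\varepsilon}=\oint_\gamma\alpha+O(\varepsilon)\pmod{2\pi i\mathbb Z}. \tag{5.9}
$$

The multivalued section $r\exp\int\alpha$ does not depend on the generator $r$. By (5.1), it does not depend on the frame either. We determine its singularities.

- The form $l\dot Ar\,dz$ equals $\dot\lambda\,dz$. It is holomorphic over $D$, because the polar parts of $\lambda$ are fixed. It is holomorphic at ramification points, because it equals $-\dot{\mathcal P}\,dz/\mathcal P_\lambda$ on the smooth curve $\mathcal P=\det(\lambda-A_0)=0$.
- The form $l\,dr$ is holomorphic away from ramification points. At a point of index $e$, take a coordinate with $z-z_*=\zeta^e$. The corresponding block of $A_0$ is multiplication by $\lambda(\zeta)$ on functions of $\zeta$. In a suitable holomorphic frame,
$$
r=(1,\zeta,\dots,\zeta^{e-1})^{\mathsf T},\qquad l=e^{-1}(1,\zeta^{-1},\dots,\zeta^{1-e}),
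$$
so that $l\,dr=\frac{e-1}2\,d\zeta/\zeta$.

Consequently $r\exp(\int\alpha)\,(dz)^{1/2}$ is a nowhere vanishing multivalued section of (5.3). By (5.7) and (5.9), its multipliers are unimodular up to $O(\varepsilon)$. Adding a holomorphic differential of size $O(\varepsilon)$ to $\alpha$ makes them exactly unimodular. This proves (5.8).

The residues of $\alpha$ are real. Thus (5.9) also shows that a different choice of loops changes $C(p)$ only by $O(\varepsilon^2)$.

By (5.6), $C(p(s))$ therefore stays within $O(\varepsilon^2)$ of the Whitham family $C_s$ through $C(p(0))$, across all the intervals of the partition. If $\mathcal N$ is small, this family stays close to $C_s^0$. Since the Jacobians are compact, the solution cannot leave the neighborhood in which our estimates hold.

Now (5.6) and (5.8) give (5.4). In particular, the Whitham families are the integral curves of the Whitham field, and Theorem 4.1 gives (4.2). ∎

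### 5.4 Proof of Theorem 5.3

Let $\overline{\mathcal B}$ be the space of all spectral curves, smooth or not, with the given exponents. It is an affine bundle over the positions $t=(z_i)$, with fiber coordinates $h\in\mathbb C^g$. We may assume that it contains a smooth curve. The singular curves then lie in the zero set of a polynomial $\Delta\not\equiv0$.

Let $X$ be the Whitham field with constant velocity $Xz_i=v^i$. It is a constant field in the coordinates $(t,\operatorname{Re}Z)$. It therefore preserves their Lebesgue measure $\mathfrak m$, which is independent of the homology basis. For this reason it suffices to treat one side of the polygon. Openness follows from continuous dependence on initial data.

*A bound on the speed.* The differential $\Omega=(X\lambda)\,dz$, with the derivative taken at fixed $z$, has purely imaginary periods. Let $\eta_i(z)$ be cutoffs with disjoint supports, equal to one near $z_i$. Then
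$$
\Omega'=\Omega+d\Big(\sum_iv^i\eta_i\lambda\Big)
$$
is a smooth closed form on $C$ whose real part is exact. Hence $\int_C\Omega'\wedge\overline{\Omega'}=0$, so its $(1,0)$- and $(0,1)$-parts have equal $L^2$ norms. The latter part is $\sum_i v^i\lambda\,\bar\partial\eta_i$.

Let $|C|$ be a weighted norm of the coefficients of the characteristic polynomial, homogeneous of degree one under scaling of $\lambda$. Away from the poles we have $\lambda=O(|C|)$. The same bound holds for the $L^2$ norm of $d\lambda$ there, because $\lambda\colon C\to\mathbb P^1$ has degree at most $Nm$. Therefore, for any smooth $\varphi(z)\ge0$ on $\mathbb P^1$ that vanishes near the poles,
$$
\int_C\varphi\,|\Omega|^2=O(|C|^2). \tag{5.10}
$$
This holds locally uniformly in $t$, however close $C$ is to a singular curve.

*No escape to infinity.* For $\varphi\not\equiv0$ put
$$
\mathcal E=\int_C\varphi\,|\lambda\,dz|^2.
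$$
By continuity and homogeneity, $\mathcal E$ is comparable to $|C|^2$. Thus (5.10) gives $X\mathcal E=O(\mathcal E)$, and trajectories remain in compact subsets of $\overline{\mathcal B}$. Differentiating the elementary symmetric functions of the eigenvalues also shows that $Xh$ is bounded on such subsets.

*Avoidance of singular curves.* Work near a point of $\overline{\mathcal B}$. Choose $\varphi=1$ outside small discs about the poles, over which the sheets stay separated.

The function $\mathcal E$ is continuous and plurisubharmonic, because $\sum_a|\lambda_a(z)|^2$ is so for each $z$. On the set of smooth curves it is smooth, with Levi form $\int_C\varphi\,|\delta\lambda\,dz|^2$. Put
$$
\varpi=dd^c(\mathcal E+|h|^2+|t|^2),\qquad n=g+m.
$$
By (5.10), $X$ has bounded length with respect to $\varpi$.

By Riemann's bilinear relations, the fiber measure $|d\operatorname{Re}Z|$ is a constant multiple of the volume form of the metric $\int_C|\delta\lambda\,dz|^2$. That metric is bounded by a multiple of $\varpi$ on the fibers. Hence $\mathfrak m=O(\varpi^n)$.

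Scale $\Delta$ so that $|\Delta|<1/e$ on the compact set in question, and put $\Phi=\log(-\log|\Delta|)$. Then $-\Phi$ is plurisubharmonic, and
$$
dd^c(-\Phi)=d\Phi\wedge d^c\Phi\qquad\text{where }\Delta\ne0.
$$
Since $\varpi$ has a bounded plurisubharmonic potential, the Chern–Levine–Nirenberg inequalities [De, Chapter III, §3] show that $\varpi^n$ and $dd^c(-\Phi)\wedge\varpi^{n-1}$ have locally finite mass. By Cauchy–Schwarz, $X\Phi\in L^1_{\rm loc}(\overline{\mathcal B},\mathfrak m)$.

We finish with an argument of the kind used by Aizenman [Ai]. For each initial point in a compact set, take the total variation of $\Phi$ along its trajectory, up to time one or until it reaches $\Delta=0$. By invariance of $\mathfrak m$, the integral of this variation is bounded by the integral of $|X\Phi|$ over a compact set. Hence $\Phi$ stays bounded on almost every trajectory, and such a trajectory never reaches $\Delta=0$. ∎

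## 6 Elliptic asymptotics of discrete Painlevé equations

We use Sakai's geometric formulation. Let $t$ range over a complex neighborhood of a real interval $[t_0,t_1]$, and assume the following.

1. The surfaces $\mathcal X_{t,\varepsilon}$ form a holomorphic family of compact rational surfaces with an anticanonical section $s_0$. The form $\omega=1/s_0$ is holomorphic and symplectic on $Y_{t,\varepsilon}=\{s_0\ne0\}$, and $H_1(Y_{t,\varepsilon};\mathbb Z)=0$.
2. The evolution is an isomorphism $G\colon\mathcal X_{t,\varepsilon}\to\mathcal X_{t+\varepsilon,\varepsilon}$ that preserves $\omega$ and is holomorphic in the parameters.
3. At $\varepsilon=0$ a second anticanonical section $s_1$, holomorphic in $t$, defines an elliptic fibration $H=s_1/s_0$. Its singular fibers in $Y_{t,0}$ are irreducible nodal or cuspidal curves, and $G$ translates each smooth fiber.
4. Each period of $\omega$ over a two-cycle continued from $\varepsilon=0$ has the form $c+2\pi i(kt+l\varepsilon)$, with $c\in\mathbb C$ and $k,l\in\mathbb Z$. The period over the class of a fiber is $2\pi i\varepsilon$.

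These are standard properties of discrete Painlevé equations [Sa, KNY, Ts]. We recall the data for two cases, where the properties hold for generic complex parameters and a suitable sign of $\omega$.

**The elliptic Painlevé equation.** Blow up $\mathbb P^1\times\mathbb P^1$ at eight points $u_1,\dots,u_8$ of a smooth biquadratic curve $\mathbb C/\Lambda$. Let the two rulings cut out pairs of points with sums $\kappa_1$ and $\kappa_2$, and put
$$
\varepsilon=2\kappa_1+2\kappa_2-\sum_i u_i.
$$
The equation is the Cremona map inducing $(\kappa_1,\kappa_2)\mapsto(\kappa_1-\varepsilon,\kappa_2+\varepsilon)$. We take $\kappa_1=\kappa_1^0-t$, $\kappa_2=\kappa_2^0+t$ and $u_8=u_8^0-\varepsilon$. If $\omega$ has residue $\pm du$, its periods are $2\pi i$ times integer combinations of the $\kappa_j$, the $u_i$ and elements of $\Lambda$.

**The equation (1.3).** Blow up the points $(a_ie^t,0)$ and $(0,b_ie^{t-\varepsilon})$ for $i=1,2$, and the points $(a_i,\infty)$ and $(\infty,b_i)$ for $i=3,4$. We take $b_1=b_1^0e^\varepsilon$ and $\omega=\pm d\log f\wedge d\log g$.

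Let $\gamma_1,\gamma_2$ be a positively oriented homology basis of a smooth fiber $H=h$. Choose two-chains $\Gamma_j\subset Y_{t,0}$ with $\partial\Gamma_j=\gamma_j$, varying continuously, and put
$$
Z_j(t,h)=\int_{\Gamma_j}\omega.
$$
The derivatives $\partial_hZ_j$ are the periods of the holomorphic differential $\omega/dH$. Hence $\operatorname{Re}Z_1$ and $\operatorname{Re}Z_2$ are local coordinates in the $h$-plane.

**Theorem 6.1.** *Assume properties 1–4.*

*(a) Let $h(t)$, $t_0\le t\le t_1$, be a path of regular values along which $\operatorname{Re}Z_1$ and $\operatorname{Re}Z_2$ are constant. Every orbit $p_n\in Y_{t_0+n\varepsilon,\varepsilon}$ that starts sufficiently near the fiber $H=h(t_0)$ satisfies, for $t=t_0+n\varepsilon\le t_1$,*
$$
p_n=U_\varepsilon(\theta_n,t,h_n)+O(e^{-c/\varepsilon})
$$
*in a finite sequence of normalized charts. Here $h_n\in\mathbb C$ and $\theta_n\in\mathbb T$ are determined by*
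$$
\begin{aligned}
I_1(t,h_n;\varepsilon)-2\pi i\varepsilon\,\theta_{n,2}&=w_1,\\
I_2(t,h_n;\varepsilon)+2\pi i\varepsilon\,\theta_{n,1}&=w_2,
\end{aligned}
\qquad\pmod{2\pi i\varepsilon\mathbb Z}. \tag{6.1}
$$
*The constants $w_j$ are fixed by $p_0$. The functions $I_j=Z_j+O(\varepsilon)$ are independent of the orbit and have complete asymptotic expansions in $\varepsilon$.*

*(b) Such a path $h(t)$ exists on all of $[t_0,t_1]$ for an open set of initial values $h(t_0)$ of full measure in $\mathbb C$.*

Thus the real parts of (6.1) determine the energy, and the imaginary parts then determine the phase.

### 6.1 First integrals

Removing the singular and infinite fibers at $\varepsilon=0$ gives a slow family with $g=1$ and $b=(t,h)$. At fixed $t$, the form $U_\varepsilon^*\omega$ is annihilated by the Cauchy–Riemann field $L$. So
$$
U_\varepsilon^*\omega=\rho\,\iota_L(d\theta_1\wedge d\theta_2\wedge dh)
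$$
for a bounded holomorphic function $\rho$.

Closedness gives $L\rho=-(\operatorname{div}L)\rho$. Here $\operatorname{div}L=O(\varepsilon)$ and $\partial_\theta\operatorname{div}L\simeq0$, so $\partial_\theta\rho\simeq0$ by Lemma 3.2. The coefficient of $d\theta_1\wedge d\theta_2$ in $U_\varepsilon^*\omega$ is therefore exponentially close to its mean. By property 4, this mean is $2\pi i\varepsilon$.

Deform $\Gamma_j$ to a chain $\Gamma_j(p)\subset Y_{t,\varepsilon}$ bounded by the $\theta_j$-circle through $p$. Let $W_j(p)$ be the integral of $\omega$ over it, which is defined modulo $2\pi i\varepsilon\mathbb Z$. Let $I_j$ be its value at $\theta=0$. Stokes' theorem gives
$$
W_1\simeq I_1-2\pi i\varepsilon\theta_2,\qquad W_2\simeq I_2+2\pi i\varepsilon\theta_1. \tag{6.2}
$$

By Theorem 4.1(a), $G$ carries the $\theta_j$-circle through $p$ exponentially close to the $\theta_j$-circle through $G(p)$. Thus $\Gamma_j(G(p))-G\Gamma_j(p)$ can be closed by an exponentially thin annulus to form a cycle $\sigma_j$. Since $G$ preserves $\omega$,
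$$
W_j(G(p))-W_j(p)\simeq\int_{\sigma_j}\omega.
$$
The cycle $\sigma_j$ is a small deformation of the corresponding cycle at $\varepsilon=0$. The period of that cycle vanishes for all nearby $t$, because at $\varepsilon=0$ the map $G$ fixes $(t,h)$ and $W_j=Z_j(t,h)$. Property 4 now gives
$$
\int_{\sigma_j}\omega\in2\pi i\varepsilon\mathbb Z.
$$

Hence $W_j$ is conserved modulo $2\pi i\varepsilon\mathbb Z$, with an exponentially small error, over $O(1/\varepsilon)$ steps. By Theorem 4.1 it is preserved to the same accuracy under changes of chart. Solving first the real parts and then the imaginary parts of (6.2) proves (a).

### 6.2 Global continuation and completion of the proof of Theorem 6.1

Extend $s_1$ smoothly to $\varepsilon\ne0$. We have $G^*s_0=s_0$ and, by compactness, $G^*s_1=s_1+O(\varepsilon)$. Therefore
$$
|H\circ G-H|\le C\varepsilon(1+|H|).
$$
Passing to the limit in (a) gives $|dh/dt|\le C(1+|h|)$, uniformly up to the singular fibers. In particular, $h(t)$ cannot escape to infinity.

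The flow of $h$ preserves the area $|d\operatorname{Re}Z_1\wedge d\operatorname{Re}Z_2|$. Its density in the $h$-plane is the area of the period parallelogram of $\omega/dH$. Let $\Delta$ be the Weierstraß discriminant of this period lattice. The density is $O(|\Delta|^{-1/6})$, since $\operatorname{Im}\tau\,|\eta(\tau)|^4$ is bounded for Dedekind's function $\eta$. At nodal and cuspidal fibers, $\Delta$ vanishes to order at most two in $h$. The density is therefore locally in $L^4$ on $[t_0,t_1]\times\mathbb C$.

In a bounded region of this three-dimensional space, the zeros of $\Delta$ form finitely many rectifiable curves. Their $C\delta$-neighborhood has volume $O(\delta^2)$, and hence invariant measure $O(\delta^{3/2})$ by Hölder's inequality.

A trajectory that reaches these curves after time $t_0+\delta$ spends time at least $\delta$ in this neighborhood. The initial values of such trajectories thus have measure $O(\delta^{1/2})$. Letting $\delta\to0$ shows that the exceptional initial values form a null set. Openness follows from continuous dependence. ∎

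## Appendix A. Elementary illustration: the Painlevé-III ($\mathrm D_7$) equation

Put $P=\varepsilon yU'/U$ in (1.4), with $y\neq0$. The equation becomes
$$
\varepsilon yU'=PU,\qquad \varepsilon yP'=8yU+\frac{2y}U-\frac{y^2}{U^2}.
$$
This system is Hamiltonian for the form $dP\wedge dU/U$, with energy
$$
H=\frac{P^2}2-8yU+\frac{2y}U-\frac{y^2}{2U^2}.
$$
In the notation of [BM], $H=y^2E$.

Following Okamoto's procedure [Ok], we add three charts. Near $U=0$, for $\sigma=\pm1$, put
$$
P=\sigma y/U+a+Uw,\qquad a=\varepsilon-2\sigma.
$$
Then
$$
\varepsilon yU'=\sigma y+aU+U^2w,\qquad \varepsilon yw'=8y-aw-Uw^2.
$$
Near $U=\infty$, put $\zeta=1/(P+\varepsilon)$ and $w=16yU-(P+\varepsilon)^2$. With $R=2y/U-y^2/U^2=O(\zeta^2)$, we obtain
$$
\varepsilon y\zeta'=-\tfrac12(1+w\zeta^2)-\zeta^2R,\qquad \varepsilon yw'=-2R/\zeta.
$$

All the right-hand sides are holomorphic near the added lines, including at $\varepsilon=0$. For $\varepsilon=0$, each chart adds one point to each level curve of $H$, and the smooth level curves become compact elliptic curves. We therefore have a slow family with an admissible field.

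The form $P\,dU/U$ is a primitive of the symplectic form. Along the added lines it has the real residues $\varepsilon\mp2$ and $2\varepsilon$. Thus $\operatorname{Re}\oint P\,dU/U$ extends continuously to all loops and is preserved by the flow. Applying this to the $\theta_j$-circles, as in Section 6.1, shows that the Whitham field preserves the real parts of both periods.

Under the substitution $\eta=iy/(4U)$, the spectral differential $h_\eta\,d\eta$ of [BM] becomes $\pm\frac14P\,dU/U$. Their two Boutroux integrals are therefore adiabatic invariants of every solution of (1.4) near a smooth level curve. The function $E(y)$ found in [BM] is the one for which both invariants are zero.

## Appendix B. Proof of Lemma 5.1

**The moduli space.** Our connections are modules over the sheaf of rings generated by functions and by vector fields $\xi$ vanishing on $D$, with the relation $\xi f-f\xi=\varepsilon\,\xi(f)$. Simpson's theorem [Si, Theorem 4.7] provides a quasi-projective moduli scheme of stable modules, relative to the parameters $(z_1,\dots,z_m,\varepsilon)$. It also provides universal families locally in the étale topology.

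At $\varepsilon=0$, a module with smooth connected spectral curve has no proper invariant subbundle, so it is stable. Its deformations, including those in the parameter directions, are obstructed by
$$
\mathbb H^2\big(\operatorname{End}E\xrightarrow{[A\,dz,\,\cdot\,]}\operatorname{End}E\otimes K(D)\big).
$$
By Serre duality, this space is dual to the space of endomorphisms that commute with $A$ and vanish on $D$. Such endomorphisms are scalar, hence zero. The moduli space is therefore smooth over the parameters at these points.

The spectral correspondence [BNR] identifies this locus with a relative Picard variety of the smooth spectral curves. The bundle $E$ is trivial exactly off the theta divisor [Be]. We take for $M$ a smooth neighborhood of this locus, with the leading eigenvalues at the poles ordered.

**The vector fields.** Trivialize $E$ in a disc about $z_i$. For the time $z_i$, let $B$ be minus the polar part of $A$ at $z_i$.

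For a time that is a coefficient of $T_i=\operatorname{diag}(T_{i,a})$, write
$$
A=\mathsf g\,A_{\rm diag}\,\mathsf g^{-1}+\varepsilon\,\mathsf g_z\mathsf g^{-1}
$$
formally in $z-z_i$. Let $B$ be the polar part of $\mathsf g(\partial_tT_i)\mathsf g^{-1}$. These are the matrices of [JMU]. They depend holomorphically on $A$ and $\varepsilon$, since the recursion for $\mathsf g$ divides only by differences of the leading eigenvalues.

Set $\delta A=[B,A]+\varepsilon B_z$. For a coefficient time, $\delta A$ has a pole of order at most $r_i+1$. For the time $z_i$, it differs from $-\varepsilon A_z$ by a matrix with such a pole, which corresponds to moving $z_i$ with velocity $\varepsilon$.

Over the dual numbers $\mathbb C[\sigma]/(\sigma^2)$, replace $A$ by $A+\sigma\,\delta A$ in the disc. Keep the connection unchanged outside, and glue by $1+\sigma B$. This first-order deformation depends holomorphically on the point of $M$, so it defines a local holomorphic vector field.

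A change of frame alters $B$ by conjugation and by a holomorphic term, and neither affects the deformation. The local fields therefore agree. When $E$ is trivial, $B$ extends holomorphically outside the disc and the field is (1.2). At $\varepsilon=0$ it preserves the spectral curve, so it is admissible.

Finally, the derivative of a universal family along this field is locally isomorphic to the deformation just constructed. That deformation is trivial away from $D$. Writing the isomorphism in local frames gives (5.2). ∎
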